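# Complete hyperkähler metrics on Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete hyperkähler metric on the Coulomb branch of every 3d $\mathcal N=4$ gauge theory with connected gauge group, for every value of the gauge coupling. The matter need not be of cotangent type, and the Coulomb branch need not be smooth or conical. The metric has the $SU(2)$ symmetry and the twistor space predicted by physics. Along the way we prove that the Moore–Tachikawa rings of Ginzburg and Kazhdan are finitely generated and have symplectic singularities, in all Lie types.

## 1. Introduction

Let $G$ be a compact connected Lie group and $E$ a quaternionic representation. Physics attaches to $(G,E)$ a complete, possibly singular, hyperkähler space, the *Coulomb branch* [SW]. Its metric depends on the gauge coupling, an invariant inner product $\kappa$ on $\operatorname{Lie}G$. Its twistor space was predicted in [BDG].

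The underlying affine Poisson scheme $M=\mathcal C_3(G;E)$ was constructed by Braverman, Finkelberg and Nakajima for $E=V\oplus V^*$ [BFN]. Teleman constructed it whenever $w_4(E)$ is the square of an integral class [T]; see also [BDFRT]. We make this assumption throughout. In cotangent type, Bellamy proved that $M$ has symplectic singularities [Bel].

The following was known about the metric.

* It exists for abelian $G$, for $E=0$ [Bi1], and in families where $M$ can be identified with a moduli space from classical gauge theory, such as $D_k$ surfaces [CH] and bow varieties [NT].
* Bielawski and Foscolo [BiF] described the expected twistor space in general and conjectured the existence of complete metrics. They related the problem, through Nahm's equations, to the same problem on an auxiliary "hyperspherical" variety, and solved that problem in special cases.
* Xu–Zhuang [XZ] and Odaka [Od], building on [NO], recently proved that every symplectic singularity is a hyperkähler cone. When $M$ is conical this gives a cone metric, which corresponds to infinite coupling. It gives neither the finite-coupling metrics nor a global metric on a non-conical $M$.

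A *hyperkähler metric on $(V,\omega)$* will mean one on the smooth locus $V^{\rm reg}$, with $I_1$ the given complex structure and $\omega_2+i\omega_3=\omega$. An isometric $SU(2)$-action is *rotating* if it acts on $(\omega_1,\omega_2,\omega_3)$ by the standard rotations. For such an action, $N$ denotes the complex generator with
$$\mathcal L_N\omega=0,\qquad \mathcal L_N(i\omega_1)=\omega,$$
and $j\in SU(2)$ denotes an element with $j^*\omega=\bar\omega$. The abelian coordinates $\varphi,v_\lambda$ and the grading of $M$ are recalled in §3.

**Theorem A.** *For all $G$, $E$ and $\kappa$, the Coulomb branch $(M,\omega)$ is a variety with symplectic singularities. It carries a hyperkähler metric with the following properties.*

1. *The inclusion $M^{\rm reg}\subset M$ identifies the metric completion of $M^{\rm reg}$ homeomorphically with $M$, and closed balls are compact.*
2. *There is a rotating $SU(2)$-action. Its circle subgroup fixing $I_1$ acts by the grading, and $\iota_N\omega=dq$ for $q=\frac12\kappa(\varphi,\varphi)$.*
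3. *The twistor space is glued from two copies of $M^{\rm reg}\times\mathbb C$ by*
$$\tilde\zeta=\zeta^{-1},\qquad \tilde\varphi=\zeta^{-2}\varphi,\qquad \tilde v_\lambda=\zeta^{-\deg v_\lambda}\,e^{\kappa(\lambda,\varphi)/\zeta}\,v_\lambda. \tag{1}$$
*Its real structure is induced by $j$, which conjugates $\varphi$ and satisfies $\overline{j^*v_\lambda}=c_\lambda v_{-\lambda}$ for constants $c_\lambda$.*

Section 7 adds masses. For generic masses, this gives complete hyperkähler metrics on the smooth deformations and resolutions of $M$ that arise from flavour symmetries.

Let $H$ be the complex Langlands dual group of $G$ and $J$ its universal centralizer. For $b\ge1$ put
$$Y_b=\operatorname{Spec}\mathbb C[H^b\times M]^{J^b}.$$

**Theorem B.** *$Y_b$ is of finite type and has symplectic singularities. It is conical if $b\ge2$ and the weights of $E$ span the dual Cartan subalgebra. It is also conical if $b\ge3$ and the weights and roots together span. In these cases it has a hyperkähler cone metric with a rotating $SU(2)$-action, whose metric completion is $Y_b$.*

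For $E=0$, the $Y_b$ are the Moore–Tachikawa schemes of Ginzburg and Kazhdan [GK1]. They reduced the Moore–Tachikawa conjecture to finite generation of these rings (see the account in [CM, §5]). Finite generation was known in type A [BFN2] and, to my knowledge, open in general.

**Method.** We obtain $M$ from $Y_b$ by Bielawski's hyperkähler slice construction. For $b=2$ this strategy is that of Bielawski and Foscolo, with $Y_2$ in the role of their hyperspherical variety. There are two main new steps. First, we prove that $Y_b$ is a conical symplectic singularity, so that [XZ] and [Od] apply. Second, we integrate the infinitesimal $SU(2)$-action on $Y_b$ and control the metric near the singular set. For general symplectic singularities this integrability is conjectural [NO, Od].

**Scope.** The metric results rely on the preprints [XZ] and [Od], through Theorem 5.2. The algebraic results do not. I do not prove uniqueness of the metric or determine its asymptotics, and I do not treat $K$-theoretic Coulomb branches.

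## 2. Two lemmas on symplectic varieties

A *symplectic variety* is a normal variety with a symplectic form on its smooth locus that extends regularly to a resolution. Such varieties have canonical, hence rational, singularities. The class is closed under products and under quotients by finite groups preserving the form [Be]. Conversely, a variety with rational singularities and a symplectic form on its smooth locus is symplectic [Na]. An open set is *big* if its complement has codimension at least 2.

**Lemma 2.1.** *Let $U$ be a normal quasi-affine variety with a symplectic form on $U^{\rm reg}$. Suppose there is a birational morphism from $U$ to an affine symplectic variety $V$, compatible with the forms. Then $\mathbb C[U]$ is finitely generated, and $\bar U=\operatorname{Spec}\mathbb C[U]$ is a symplectic variety containing $U$ as a big open set.*

*Proof.* Let $\hat V\to V$ be a $\mathbb Q$-factorial terminalization [BCHM, Cor. 1.4.3]. Its prime divisors are exactly the divisorial valuations with a centre on $V$ along which the symplectic volume form has order zero. Every prime divisor of $U$ is therefore a prime divisor of $\hat V$. As $U$ and $\hat V$ are birational, only finitely many prime divisors of $\hat V$ remain. Let $D$ be their sum. By normality,
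$$\mathbb C[U]=\mathbb C[\hat V\setminus D]=\bigcup_k H^0(\hat V,kD).$$
For small rational $\epsilon>0$, the pair $(\hat V,\epsilon D)$ is klt, and $K_{\hat V}+\epsilon D\sim_{\mathbb Q}\epsilon D$ is big over $V$. Its log canonical ring is finitely generated [BCHM, Thm. 1.2] and surjects onto $\mathbb C[U]$.

Since $U$ is quasi-affine, it is open in $\bar U$. The complement contains no divisor, because some function would have a pole along that divisor only. So the form is symplectic on $\bar U^{\rm reg}$. Finally, as in [Bel], some resolution of $\bar U$ maps to a resolution of $V$, so the form is regular on it. ∎

**Lemma 2.2.** *Let a torus $\mathsf T$ act on an affine symplectic variety $V$, and let $L$ be the zero fibre of a moment map. Suppose that $\delta\in\mathbb C[V]^{\mathsf T}$ is such that $L_\delta=L\cap\{\delta\ne0\}$ is irreducible with free $\mathsf T$-action. Then the normalization $Z$ of the closure of $L_\delta/\mathsf T$ in $V/\!/\mathsf T$ is a symplectic variety.*

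*Proof.* Choose a generic character of $\mathsf T$, so that all semistable points have finite stabilizers. The points of $L_\delta$ are semistable.

Let $x\in L^{ss}$, and let $m_1,\dots,m_k$ be the components of the moment map. Choose functions $g_1,\dots,g_k$ that restrict to local coordinates on the orbit of $x$. The matrix $\{m_i,g_l\}(x)$ is invertible. The Hamiltonian flows of the $g_l$ therefore give an analytic isomorphism $(V,x)\cong(L,x)\times(\mathbb C^k,0)$.

It follows that $L^{ss}$ has rational singularities, and so does a slice $\Sigma\subset L^{ss}$ to the orbit of $x$. The form is symplectic on $\Sigma^{\rm reg}$ by ordinary reduction, so $\Sigma$ is a symplectic variety. By Luna's slice theorem, $L^{ss}/\mathsf T$ is locally a finite quotient of such a $\Sigma$, and hence is symplectic.

The component of $L^{ss}/\mathsf T$ containing $L_\delta/\mathsf T$ is projective and birational over $Z$. It is isomorphic to $Z$ over a big open set, and its resolutions are resolutions of $Z$. So $Z$ is symplectic. ∎

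## 3. What we use about Coulomb branches

Let $\Lambda$ be the cocharacter lattice of a maximal torus of $G$, and $W$ the Weyl group. Put $\mathfrak t=\Lambda\otimes\mathbb C$, with points $\varphi$, and $\mathfrak c=\mathfrak t/W$. Let $\delta$ be the product of all roots $\alpha$ of $G$. A subscript $\delta$ denotes the locus $\delta\neq0$.

Let $K\subset H$ be a compact form and $B=AU$ a Borel subgroup, where $A=\operatorname{Spec}\mathbb C[\Lambda]$. The inner product $\kappa$ on $i\Lambda_{\mathbb R}$ determines invariant inner products on $\mathfrak k^*$ and $\mathfrak k$. We use their bilinear extension $\langle\ ,\ \rangle$ to identify $\mathfrak h^*=\mathfrak h$ and $\mathfrak t=\operatorname{Lie}A$.

Let $S=e+\ker\operatorname{ad}f\cong\mathfrak c$ be the Kostant slice, where $e$ is the sum of the simple root vectors. Its group scheme of centralizers is $J\to\mathfrak c$, which is smooth and commutative. The manifold $P=H\times S$ has the symplectic form $\omega_P=d\langle s,h^{-1}dh\rangle$. Its moment map $(h,s)\mapsto\operatorname{Ad}_hs$ is a $J$-torsor over the regular set $\mathfrak h_{\rm reg}$.

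By Kostant's theorem there is a unique morphism $u:\mathfrak t\to U_-$ with $\operatorname{Ad}_{u(\varphi)}(e+\varphi)\in S$. The centralizer of $e+\varphi$ lies in $B$. Conjugating by $u(\varphi)$ and projecting to $A$ gives the standard $W$-equivariant homomorphism
$$\iota:J\times_{\mathfrak c}\mathfrak t\to A\times\mathfrak t,$$
which is an isomorphism over $\mathfrak t_\delta$.

Let $\pm\nu_1,\dots,\pm\nu_m$ be the nonzero weights of $E$. The abelian Coulomb branch $X$ is the spectrum of the Poisson subalgebra of $\mathbb C[T^*A]$ with $\mathbb C[\mathfrak t]$-basis
$$v_\lambda=z^\lambda\prod_i\nu_i^{\max(0,-\nu_i(\lambda))},\qquad\lambda\in\Lambda.$$
It is a symplectic variety [Bel] with a Hamiltonian $A$-action. We grade it by $\deg\mathfrak t^*=2$ and $\deg v_\lambda=\sum_i|\nu_i(\lambda)|$, so that $\omega$ has degree 2.

**Proposition 3.1.** *$M$ is an affine symplectic variety, faithfully flat over $\mathfrak c$, with the following properties.*

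* **(C1)** *$W$ acts on $X$ by Poisson automorphisms covering its action on $\mathfrak t$. We have $wv_\lambda\in\mathbb C^*v_{w\lambda}$, and $v_\lambda$ is invariant for $\lambda\in\Lambda^W$.*
* **(C2)** *$\mathbb C[X]^W\subset\mathbb C[M]\subset\mathbb C[X]^W[\delta^{-1}]$ as graded Poisson algebras.*
* **(C3)** *The action of $J$ on $M_\delta$ defined by $\iota$ extends to $M$.*
* **(C4)** *Let $f=\sum f_\lambda v_\lambda\in\mathbb C[M]$, and let $\lambda$ have maximal length among the coweights with $f_\lambda\ne0$. Then $e_\lambda f_\lambda$ is a polynomial, where $e_\lambda=\prod_{\alpha>0}\alpha^{|\alpha(\lambda)|}$.*

*Proof.* By definition $\mathbb C[M]$ is the equivariant homology of the affine Grassmannian with certain constructible coefficients. Freeness over $\mathbb C[\mathfrak c]$ and (C1)–(C3) are in [T, Thms. 1, 2 and §§5–6]; for cotangent type see also [BFN, §§4–5]. For $\lambda\in\Lambda^W$, the element $v_\lambda$ is the class of a $G$-fixed point. Our grading differs from the cohomological one by a linear function on $\pi_1G$, which labels the components of the Grassmannian. So it also grades $\mathbb C[M]$.

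Near a general point of a root hyperplane, $M$ is étale locally the Coulomb branch of a group of semisimple rank one, and the representation may be taken of cotangent type [T, §7]. Such branches are normal varieties, symplectic on the smooth locus [BFN, §6]. Hence the part of $M$ over a big open subset of $\mathfrak c$, with its map to $X/W$, satisfies the hypotheses of Lemma 2.1. By freeness its ring of functions is $\mathbb C[M]$. So $M$ is a symplectic variety.

For (C4), take the least $\ell$ such that $f$ comes from the closed union of the Bruhat strata with $|\lambda|\le\ell$. Then $f_\lambda=0$ for $|\lambda|>\ell$. The strata with $|\lambda|=\ell$ are smooth and open in this union, and $f$ restricts to a nonzero class on them. By fixed-point localization, the corresponding $f_\lambda$ are not all zero, and each is a polynomial divided by the Euler class $\pm e_\lambda$ of the tangent space. ∎

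The rest of the paper uses only Proposition 3.1.

## 4. The varieties $Y_b$

Write $s(x)\in S$ for the image of $x\in M$ in $\mathfrak c$. The fibre power $J^b$ acts on $H^b\times M$ by
$$(g_i)\cdot(h_i,x)=(h_ig_i^{-1},\ g_1\cdots g_b\,x).$$
By descent along $P\to\mathfrak h_{\rm reg}$, the quotient $Y_b^\circ$ exists and is affine over $\mathfrak h_{\rm reg}\times_{\mathfrak c}\dots\times_{\mathfrak c}\mathfrak h_{\rm reg}$. In particular it is quasi-affine. The quotient map is smooth and surjective, so $Y_b^\circ$ is normal and irreducible. By definition $\mathbb C[Y_b]=\mathbb C[Y_b^\circ]$.

The submanifold $H^b\times M^{\rm reg}\subset P^b\times M^{\rm reg}$ is defined by equating the $b+1$ maps to $\mathfrak c$. Functions on $\mathfrak c$ Poisson commute, and they generate the action of $\operatorname{Lie}J$ on both $P$ and $M$. So this submanifold is coisotropic, and its null distribution is tangent to the $J^b$-orbits.

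The restricted form descends over $\mathfrak c_\delta$, where the orbits are connected. It then descends everywhere, since the quotient map is smooth and surjective. We obtain a symplectic form $\omega$ on the smooth locus of $Y_b^\circ$. The left $H^b$-action has moment map $\mu=(\operatorname{Ad}_{h_i}s(x))_i$.

**Proposition 4.1.** *$Y_b$ is an affine symplectic variety.*

*Proof.* Let $Q$ be the affine closure of $T^*(H/U)=H\times^U\mathfrak b$. It is a symplectic variety by Gannon's theorem [Ga]. (The reductive case is a finite quotient of the product of a semisimple case with the cotangent bundle of a torus.) The torus $A$ acts on the right, with moment map $Q\to\mathfrak t$.

The open set $Q^\circ=H\times^U(\mathfrak b\cap\mathfrak h_{\rm reg})$ is big in $T^*(H/U)$. Indeed, it contains every fibre over $\mathfrak t_\delta$ and is dense in every other fibre. The same argument applies to fibre powers over $\mathfrak t$.

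Following [GK2], define
$$\theta:H\times\mathfrak t\to Q^\circ,\qquad\theta(h,\varphi)=[hu(\varphi),\,e+\varphi].$$
Then $\theta(hg,\varphi)=\theta(h,\varphi)\iota(g)$ for $g\in J$. So $\theta$ identifies $Q^\circ$ with $(H\times\mathfrak t)\times^JA$, both being $A$-torsors over $\mathfrak h_{\rm reg}\times_{\mathfrak c}\mathfrak t$.

The Liouville form pulls back under $\theta$ to $\langle s,h^{-1}dh\rangle+\langle e,u^{-1}du\rangle$. The last term is closed, because $\langle e,\cdot\rangle$ is a character of $\operatorname{Lie}U_-$. Thus $\theta^*\omega_Q=\omega_P$. It follows that $\theta(h,\varphi)a\mapsto\theta(h,w\varphi)w(a)$ is a symplectic $W$-action on $Q^\circ$, hence on $Q$.

Let $A^b$ act on $V=Q^b\times X$ by $(q_ia_i^{-1},a_1\cdots a_bx)$. Its zero level $L$ is the fibre product over $\mathfrak t$. The map $\theta$ identifies $L_\delta$ with $H^b\times X_\delta$, which is irreducible with free $A^b$-action. Lemma 2.2 gives a symplectic variety $Z$. The group $W$ acts on it symplectically, and $(Z/W)_\delta=(Y_b^\circ)_\delta$ with the same form.

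Let $\tilde M$ be the normalization of $M$ in the function field of $X$. Since $\mathbb C[X]$ is integral over $\mathbb C[X]^W\subset\mathbb C[M]$, there is a morphism $\tilde M\to X$. Together with $\theta$ it gives a $W$-equivariant morphism $H^b\times\tilde M\to L$. By normality this induces $H^b\times\tilde M\to Z$, and hence $H^b\times M\to Z/W$.

The last map is $J^b$-invariant over $\mathfrak c_\delta$, hence everywhere. It descends to a birational morphism $Y_b^\circ\to Z/W$ compatible with the forms. Now apply Lemma 2.1. ∎

Because $Y_b^\circ$ is affine over the regular locus, we have $Y_b^\circ=\mu^{-1}(\mathfrak h_{\rm reg}^b)$ inside $Y_b$. Consequently
$$\mu^{-1}(S^b)=M,\qquad M\cap Y_b^{\rm reg}=M^{\rm reg},\tag{2}$$
and $\omega$ restricts to the symplectic form of $M$.

Let $\gamma:\mathbb C^*\to A$ be the cocharacter $\sum_{\alpha>0}\alpha$. We grade $P$ and $Y_b$ by
$$t\cdot(h,s)=(h\gamma(t),\,t^2\operatorname{Ad}_{\gamma(t)}^{-1}s),\qquad t\cdot[h_i,x]=[h_i\gamma(t),\,t\cdot x].\tag{3}$$
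These actions commute with the left actions, and they give degree 2 to the symplectic forms and moment maps.

**Proposition 4.2.** *Under either hypothesis of Theorem B, the grading of $\mathbb C[Y_b]$ is nonnegative, with only constants in degree zero.*

*Proof.* Let $f\neq0$ have degree $d$. Write $f=\sum f_\lambda v_\lambda$ with $f_\lambda\in\mathbb C[H^b\times\mathfrak t_\delta]$. By $W$-invariance, there is a dominant $\lambda$ of maximal length with $f_\lambda\ne0$. By (C4), $e_\lambda f_\lambda$ is regular on $H^b\times\mathfrak t$.

By $J^b$-invariance, $e_\lambda f_\lambda$ transforms under each copy of $J$ by the character $\lambda\circ\iota$. It is therefore the pullback under $\theta$ of a function of $A^b$-weight $(\lambda,\dots,\lambda)$ on the $b$-th fibre power of $Q^\circ$ over $\mathfrak t$. This function extends to the fibre power of $T^*(H/U)$, which is a vector bundle over $(H/U)^b$.

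We have $u(t^2\varphi)=\gamma(t)^{-1}u(\varphi)\gamma(t)$, and hence
$$\theta(h\gamma(t),t^2\varphi)=[hu(\varphi),\,t^2(e+\varphi)]\cdot\gamma(t).$$
So $\deg(e_\lambda f_\lambda)=2k+b\sum_{\alpha>0}\alpha(\lambda)$, where $k\ge0$ is the degree along the fibres of the vector bundle. Therefore
$$d=2k+\sum_i|\nu_i(\lambda)|+(b-2)\sum_{\alpha>0}\alpha(\lambda).$$
Thus $d\geq0$. If $d=0$, then $\lambda=0$ and $k=0$. In that case $f$ is a function on the projective variety $(H/B)^b$, so it is constant. ∎

We record two further facts.

* **(Y1)** The function $D=\delta\prod\nu_i^2\in\mathbb C[\mathfrak c]$ is a nonzero homogeneous polynomial in $\mu$ that vanishes on $Y_b^{\rm sing}$. Indeed, where $D\neq0$ the moment map is regular semisimple and $M$ is smooth.
* **(Y2)** For a character $\chi\in\Lambda^W$ of $H$, the $H^b$-semi-invariants of weight $(\chi,\dots,\chi)$ form the free $\mathbb C[\mathfrak c]$-module generated by $\hat v_\chi=\chi(h_1\cdots h_b)v_\chi$. Indeed, $J$-invariance forces such a function to be $f_\chi\hat v_\chi$ with $f_\chi\in\mathbb C[\mathfrak c_\delta]$, and $f_\chi$ is a polynomial by (C4).

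## 5. The cone metric

### 5.1. Tame metrics

Call a Kähler metric on the smooth locus of a normal affine variety $V$ *tame* if the following hold.

* **(T1)** Metrically bounded subsets are relatively compact in $V$.
* **(T2)** For each $f\in\mathbb C[V]$, the norm $|df|$ is locally bounded on $V$.
* **(T3)** The Kähler form has a potential that is locally Hölder on $V$, with respect to an affine embedding.

**Lemma 5.1.** *The completion of a tame metric is homeomorphic to $V$, and its closed balls are compact.*

*Proof.* We first show that each $x\in V$ has neighbourhoods whose smooth parts have arbitrarily small diameter. The argument adapts one of Y. Li [YL].

Present a neighbourhood of $x$ as a finite cover $\pi$ of a ball $\mathbb B\subset\mathbb C^n$, with $\pi^{-1}(0)=\{x\}$, unramified off a hypersurface $\Sigma$. Let $\psi$ be the sum of the potential over the sheets. It is plurisubharmonic. It is Hölder, of some exponent $2a>0$, since the fibres of $\pi$ vary Hölder continuously.

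Let $w$ be the minimum of 1 and the distance from a chosen point in the Kähler manifold $(\mathbb B\setminus\Sigma,dd^c\psi)$. In Euclidean terms $|\nabla w|^2\le C\Delta\psi$. So $w$ extends as a $W^{1,2}_{\rm loc}$ function, and on any small ball of radius $t$ near $0$,
$$\int|\nabla w|^2\le Ct^{2n-2+2a}.$$
By Morrey's lemma $w$ is $a$-Hölder near $0$, uniformly in the chosen point.

Lifting paths, we see that $\pi^{-1}(\mathbb B_t\setminus\Sigma)$ is covered by $\deg\pi$ metric balls of radius $Ct^a$. This set is connected by normality, so its diameter is $O(t^a)$. This proves the first claim.

We thus obtain a continuous map from $V$ to the completion. It is surjective and proper by (T1), and injective by (T2). ∎

### 5.2. The analytic input

Let $o\in Y$ be a symplectic singularity of dimension $n$. Let $\operatorname{val}$ be the unique valuation that minimizes the normalized volume and has log discrepancy $n$. Put $C=\operatorname{Spec}\operatorname{gr}_{\rm val}\mathcal O_{Y,o}$, and let $\xi$ be the derivation given by its real grading.

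**Theorem 5.2** (Xu–Zhuang, Odaka).

1. *$(Y,\operatorname{val})$ and $(C,\xi)$ are formally isomorphic. The initial term of $\omega$ is a symplectic form of weight 2 on $C$* [XZ, Thms. 1.1, 2.1, 6.2].
2. *$C^{\rm reg}$ has a Ricci-flat Kähler cone metric whose dilations are generated by $\xi$. Its squared radius is locally bounded and plurisubharmonic on $C$, and is comparable to a continuous proper homogeneous function* [Od, Thm. 1.2, Lemma 2.1].
3. *Every reflexive 2-form of weight 2 is parallel for this metric* [Od, Thm. 1.1].

We also use two standard facts about such metrics. Their isometries contain a maximal compact subgroup of $\operatorname{Aut}(C,\xi)^\circ$ (Matsushima's theorem; see [HL, Li]). If $\xi$ has integral weights, the metric comes from a Kähler–Einstein metric on a log Fano pair, and so the radius is continuous [BBEGZ, §3].

**Proposition 5.3.** *Let $Y=Y_b$ be as in Proposition 4.2. Then $(Y,\omega)$ has a tame $K^b$-invariant hyperkähler cone metric whose dilations are given by the grading. It has a rotating $SU(2)$-action commuting with $K^b$, and $\iota_N\omega=0$.*

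*Proof.* Let $\xi_0$ generate the grading, and put $n=\dim Y$.

**Step 1: an invariant metric.** By Theorem 5.2(1), the completed local ring at the vertex has a derivation that induces the grading on $\operatorname{gr}_{\rm val}$. The group $U(1)\times K^b$ preserves $\operatorname{val}$ by uniqueness, so we may average this derivation over it.

The average $\xi$ preserves each finite-dimensional space $\mathbb C[Y]_d$. It is diagonalizable there, since it acts by distinct scalars on the graded pieces of the valuation filtration. Hence $(Y,\xi)\cong(C,\xi)$, and $\xi$ commutes with $\mathbb C^*\times H^b$.

Consider the vector space of closed $H^b$-invariant reflexive 2-forms of $\xi_0$-degree 2. The symplectic ones form a Zariski open subset, since the top power of any form in this space is a constant multiple of that of $\omega$. The algebraic group $\operatorname{Aut}^{\mathbb C^*\times H^b}(Y)$ has open orbits on this subset. Indeed, for $\omega'$ symplectic and $\sigma$ arbitrary, we have $\sigma=\mathcal L_\eta\omega'$ where $\iota_\eta\omega'=\frac12\iota_{\xi_0}\sigma$. So the group acts transitively. The subset contains both $\omega$ and its initial term. After conjugating $\xi$, we may thus assume that $\omega$ has $\xi$-weight 2.

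By Matsushima's theorem and the conjugacy of maximal compact subgroups, we may choose the cone metric $g_0$ to be $K^b$-invariant. The form $\omega$ is parallel. Write $\operatorname{Re}\omega=g_0(\mathsf A\cdot,\cdot)$ and set $g=g_0(|\mathsf A|\cdot,\cdot)$. This is a hyperkähler metric on $(Y,\omega)$, with $I_2=\mathsf A|\mathsf A|^{-1}$.

The metric $g$ has the same connection as $g_0$, so the real dilation field $\mathcal E$ still satisfies $\nabla\mathcal E=\mathrm{id}$. Thus $g$ is a cone metric, and its radius $r=|\mathcal E|$ is comparable to that of $g_0$. With $dd^c=i\partial\bar\partial$, the function $r^2/2$ is a potential for every complex structure. Since $|dr|=1$, (T1) holds.

**Step 2: the infinitesimal action.** The Killing fields $I_a\mathcal E$ span a rotating $\mathfrak{su}(2)$. They have length $r$, preserve $r$, commute with $K^b$, and rotate the three homogeneous moment maps.

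The field $N$ has type $(0,1)$, so $\iota_N\omega=0$. With $F=-\bar N$, the triple $(N,[N,F],F)$ is a standard $\mathfrak{sl}_2$-triple. A holomorphic function $f$ of $\xi$-weight $d$ is a highest weight vector of weight $d$.

For $\zeta\in\mathbb C$, let $\Phi_\zeta$ be the flow of $(\zeta F-\bar\zeta N)/|\zeta|$ for time $\arctan|\zeta|$. For $y\in Y^{\rm reg}$, let $\varrho(y)$ be the radius of the largest disc about $0$ on which $\Phi_\zeta y$ is defined. The Gauss decomposition in $SL_2$ and real analyticity give, for $|\zeta|<\varrho(y)$,
$$f(\Phi_\zeta y)=(1+|\zeta|^2)^{-d/2}f_\zeta(y),\qquad f_\zeta=\sum_{k\ge0}\frac{\zeta^k}{k!}F^kf.\tag{4}$$
For the function $D$ of (Y1), the series $D_\zeta$ is a polynomial in $\zeta$, because $D$ is a polynomial in the moment map.

**Step 3: no mass on the singular set.** Let $h_k$ equal $|dD|^2/|D|^2$ on $\{e^{-k-1}\le|D|\le e^{-k}\}$, and zero elsewhere. Then
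$$h_k\,dV\le C\,dd^c\log(|D|^2+e^{-2k})\wedge\omega_1^{n-1}.$$
Since $\omega_1$ has locally bounded potential, the right side converges weakly on $Y$ to a multiple of $[\operatorname{div}D]\wedge\omega_1^{n-1}$ [De, III.3–4]. The limit is a Monge–Ampère measure of a bounded potential on the divisor. It does not charge $Y^{\rm sing}$, which has codimension at least 2 in $Y$.

Hence, for each $R$, the integrals $\int_{r\le R}h_k\,dV$ are bounded. Moreover, for each $\epsilon>0$ there is a compact set $\Omega\subset Y^{\rm reg}$ with
$$\limsup_{k\to\infty}\int_{\{r\le R\}\setminus\Omega}h_k\,dV<\epsilon.\tag{5}$$

**Step 4: $\varrho=\infty$ almost everywhere.** Fix $\varrho_0<\infty$, and let
$$\mathcal B=\{y:\ r(y)\le1,\ D(y)\ne0,\ \varrho(y)<\varrho_0\}.$$
For $y\in\mathcal B$, choose $\zeta_0$ with $|\zeta_0|=\varrho(y)$ at which the flow is undefined.

As $\zeta\to\zeta_0$ within the disc, $\Phi_\zeta y$ leaves every compact subset of $Y^{\rm reg}$. Otherwise the local $SU(2)$-action, which is defined for a uniform time on compact sets, would extend the map across $\zeta_0$. Since $r$ is preserved, $\Phi_\zeta y$ approaches $Y^{\rm sing}$. So $\zeta_0$ is a zero, of some order $l\geq1$, of the nonzero polynomial $D_\zeta(y)$.

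Put $w(\zeta)=D(\Phi_\zeta y)$. By (4), $w$ is $(\zeta-\zeta_0)^l$ times a smooth function that is nonzero at $\zeta_0$. Also $|\nabla_\zeta w|\le C|dD|(\Phi_\zeta y)$, since the Killing fields have bounded length. Integrate $|\nabla w|^2/|w|^2$ over the part of a small right-angled sector at $\zeta_0$ where $e^{-k-1}\le|w|\le e^{-k}$. This gives
$$\liminf_{k\to\infty}\int_{|\zeta|<\varrho(y)}(1_{Y\setminus\Omega}\,h_k)(\Phi_\zeta y)\,d^2\zeta\ \ge\ c>0,$$
where $c$ is independent of $y$ and of the compact set $\Omega\subset Y^{\rm reg}$.

Each $\Phi_\zeta$ is injective and preserves volume and $r$ on its domain. Fatou's lemma, Fubini's theorem and (5) now give $c\operatorname{vol}(\mathcal B)\le\pi\varrho_0^2\,\epsilon$ for every $\epsilon>0$. So $\mathcal B$ has measure zero.

Thus for almost every $y$, the function $f_\zeta(y)$ in (4) is entire. It is $O(|\zeta|^d)$, because $f$ is bounded on level sets of $r$. So $F^kf=0$ for $k>d$, almost everywhere and hence everywhere. Each homogeneous $f$ therefore generates a finite-dimensional $\mathfrak{sl}_2$-module, and its weight $d$ is an integer. In particular, $r$ is continuous on $Y$.

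**Step 5: the action integrates.** Choose homogeneous generators $f_i$ of $\mathbb C[Y]$, of weights $d_i$. Define
$$\Psi:Y^{\rm reg}\to\mathbb V=\bigoplus_i\mathbb C[\zeta]_{\le d_i},\qquad\Psi(y)=(f_{i,\zeta}(y))_i.$$
The space $\mathbb V$ is an $SU(2)$-module, and $\Psi$ is infinitesimally equivariant. Evaluation $\pi$ at $\zeta=0$ satisfies $\pi\Psi=\mathrm{id}$.

Let $\hat Y$ be the closure of the image of $\Psi$. By Step 4 and continuity, both $\hat Y$ and the function $r\circ\pi$ on it are $SU(2)$-invariant. Also $\hat Y\cap\pi^{-1}(Y^{\rm reg})=\Psi(Y^{\rm reg})$.

Fix $a\in SU(2)$, and consider $\phi=\pi\circ a\circ\Psi:Y^{\rm reg}\to Y$. This map is holomorphic for the correspondingly rotated complex structure on the source. That holds locally for $a$ near 1, and then for all $a$ by analyticity. The map has dense image and is injective on $\phi^{-1}(Y^{\rm reg})$, which is the complement of a proper analytic subset.

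The fibres of $\phi$ are discrete, since the strictly plurisubharmonic function $r^2=r^2\circ\phi$ is constant on them. So $\phi$ is locally a finite map of degree one onto a normal space, and hence a local isomorphism. Its image therefore lies in $Y^{\rm reg}$. Thus $\Psi(Y^{\rm reg})$ is $SU(2)$-invariant, and $SU(2)$ acts on $Y^{\rm reg}$.

**Step 6: $\xi=\xi_0$.** The field $\xi-\xi_0$ is symplectic, $H^b$-invariant and of degree zero. Its Hamiltonian lies in $\mathbb C[\mathfrak c]_2$, by (Y2) with $\chi=0$. So it is the action of a central element $z\in\mathfrak h$.

The map $\tau f=\overline{j^*f}$ takes homogeneous holomorphic functions to homogeneous holomorphic functions. It is therefore an antilinear automorphism of $\mathbb C[Y]$. It preserves $\xi$-weights and commutes with $K^b$. By (Y2), it sends $\hat v_\chi$ to a constant multiple of $\hat v_{-\chi}$. These two functions have the same $\xi_0$-degree, so $\chi(z)=-\chi(z)$ for every character $\chi$ of $H$. Hence $z=0$.

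**Step 7: $r^2$ is semialgebraic.** By Step 5, the map $(y,\zeta)\mapsto\Psi(y)(\zeta)$ identifies the twistor space with $(Y^{\rm reg}\times(\mathbb C^2\setminus0))/\mathbb C^*$. Consider the algebraic set of those $p\in\mathbb V$ with $p(\zeta)\in Y$ for all $\zeta$. Its tangent space at $\Psi(y)$ embeds in the sections of the normal bundle $\mathcal O(1)^n$ of a twistor line [HKLR]. So its dimension there is at most $2n$.

Hence the algebra generated by the functions $F^kf_i$ has transcendence degree at most $2n$. This algebra is $SU(2)$-stable, so it contains both $\mathbb C[Y]$ and $j^*\mathbb C[Y]=\overline{\mathbb C[Y]}$. Together these already have transcendence degree $2n$. Each $Ff_i$ is thus real analytic on $Y^{\rm reg}$ and algebraic over the real polynomial functions. It is therefore semialgebraic [BCR, §8.1].

The field $F$ has type $(1,0)$, and $r^2$ is a constant multiple of $\omega(\mathcal E,F)$. So $r^2$ is semialgebraic, and so is the metric. Łojasiewicz's inequalities [BCR, §2.6] now give (T3). They also give, for each $f\in\mathbb C[Y]$, a bound $|df|\le C|D|^{-l}$ on bounded sets.

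**Step 8: (T2).** Let $f$ be homogeneous of degree $d\ge1$. Put $u_0=|f|^2/r^{2d}$, which is bounded, and $u_1=|df|^2/r^{2d-2}$. We have $\Delta|f|^2=2|df|^2$. By Bochner's formula, $\Delta\log|df|^2\ge0$ where $df\neq0$. Hence
$$r^2\Delta(\log u_1+u_0)\ge2u_1-C.$$
Choose $C'$ so that the right side is positive wherever $\log u_1+u_0\ge C'$. Let $\Theta$ be a smooth convex function that vanishes on $(-\infty,C']$ and has $0<\Theta'\le1$ elsewhere.

Then $\psi=\Theta(\log u_1+u_0)$ is dilation invariant and subharmonic, strictly so where it is positive. By Step 7, $\psi\le C(1+|\log|D||)$ on annuli. We show that $\psi=0$, by an integration by parts like that in [Od, §2].

Let $\beta(r)\ge0$ be a smooth function supported in $1\le r\le2$. Let $\chi_L=\eta(-\log|D|/L)$, where $\eta$ is a smooth cutoff equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Then $\beta\chi_L$ has compact support in $Y^{\rm reg}$. Since $\nabla\psi\perp\nabla\beta$,
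$$\int\beta\chi_L\Delta\psi=\int\beta\psi\,\Delta\chi_L+\int\psi\,\langle\nabla\beta,\nabla\chi_L\rangle .$$

On the support of $\nabla\chi_L$ in the annulus we have $\psi\le CL$. The radial derivative of $\chi_L$ is $O(1/L)$, and the volume of this support tends to zero. So the last integral tends to zero as $L\to\infty$.

Since $\log|D|$ is harmonic where $D\ne0$, we have $|\Delta\chi_L|\le CL^{-2}\sum_{L\le k\le2L}h_k$. Take $\Omega$ as in (5). Its contribution to the first integral on the right is $O(1/L)$, because $\psi$ is bounded there. The complement contributes at most $C\epsilon$ for large $L$.

By Fatou's lemma $\Delta\psi=0$, so $\psi=0$. Thus $|df|\le Cr^{d-1}$, which proves (T2). ∎

Propositions 4.1, 4.2 and 5.3, together with Lemma 5.1, prove Theorem B.

## 6. Proof of Theorem A

### 6.1. Nahm's equations

Consider $\mathfrak k$-valued solutions on $(0,\ell]$ of
$$\dot T_1+[T_0,T_1]+[T_2,T_3]=0\quad\text{and its cyclic permutations}.$$
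We require $T_0$ to be regular, and $T_1,T_2,T_3$ to have simple poles at $0$ with residues given by a fixed principal $\mathfrak{su}(2)$. Let $\mathcal P_\ell$ be the quotient by gauge transformations trivial at both ends.

By [Bi1] and [Bi2, Thm. A.1], the $L^2$ metric on $\mathcal P_\ell$ is complete and hyperkähler. Gauge transformations at $t=\ell$ give a tri-Hamiltonian $K$-action, with moment maps $T_a(\ell)$ up to sign. With $\mathsf a=T_0+iT_1$ and $\mathsf b=T_2+iT_3$, the holomorphic symplectic form is $\int\langle d\mathsf a\wedge d\mathsf b\rangle$. As a Hamiltonian $H$-manifold, $\mathcal P_\ell$ is $(P,-\omega_P)$. The sign is a convention, since $-S$ is also a Kostant slice. The centre of $K$ contributes a flat factor, up to a finite quotient.

Rotating $(T_1,T_2,T_3)$, and restoring the residues by a gauge transformation trivial at $\ell$, gives a rotating $SU(2)$-action that commutes with $K$. We need three more properties.

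**(N1)** *The Killing field of $\eta\in\mathfrak k$ has squared norm at least $|\eta|^2/\ell$.*

Its horizontal representative is an infinitesimal gauge transformation $u$ with $u(0)=0$ and $u(\ell)=\eta$. The squared norm is at least $\int|\dot u+[T_0,u]|^2\ge|\eta|^2/\ell$.

**(N2)** *The identification with $P$ can be chosen so that the circle fixing $I_1$ acts by (3).*

This is clear for a torus, so let $H$ be semisimple. Both actions commute with $H$ and give weight 2 to the form and the moment map. Their generators therefore differ by the Hamiltonian field of an entire function $\sum_{d\ge4}\psi_d$ on $\mathfrak c$, where $\deg\psi_d=d$. Conjugating by the time-one flow of $\pm\sum\psi_d/(d-2)$ removes the difference.

**(N3)** *$\iota_N\omega=\frac\ell2\,d\langle s,s\rangle$.*

The $(1,0)$-part of $N$ is the variation $(\mathsf a',\mathsf b')=(\mathsf b,0)$ plus an infinitesimal complex gauge transformation $u$. Here $u(\ell)=0$, and $u(0)$ is a multiple of the residue of $\mathsf b$. Pair this with a tangent vector $(\mathsf a',\mathsf b')$, and use the linearization of $\dot{\mathsf b}+[\mathsf a,\mathsf b]=0$. The result is
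$$\int_0^\ell\langle\mathsf b,\mathsf b'\rangle\,dt\ \pm\ \langle u(0),\mathsf b'(0)\rangle.$$
The quantity $\langle\mathsf b,\mathsf b\rangle=\langle s,s\rangle$ is independent of $t$, and hence so is $\langle\mathsf b,\mathsf b'\rangle$. The boundary term is a multiple of $\lim_{t\to0}t\langle\mathsf b,\mathsf b'\rangle=0$. This proves (N3).

### 6.2. The quotient

Assume for now that the roots and weights span $\mathfrak t^*$. Equivalently, no central circle of $G$ acts trivially on $E$. Take $b=3$; one may take $b=2$ if the weights alone span. Put
$$\mathcal V=(\mathcal P_{1/b})^b\times Y_b,$$
with the diagonal action of $K^b$. This action is free. By (2), the complex zero level is $H^b\times M$, embedded by $(h,x)\mapsto((h_i,s(x))_i,\,hx)$. The complex symplectic quotient is $(M,\omega)$.

The manifold $\mathcal P_\ell$ is Stein. Its form $\omega_1$ is exact, being a Lie derivative of $\omega_2$. So $\omega_1$ has a $K$-invariant potential $\phi$. After adding a real combination of the functions $\log|\chi(h)|$, for characters $\chi$ of $H$, this potential defines the given real moment map. Set
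$$\mathcal K(h,x)=\sum_i\phi(h_i,s(x))+\tfrac12r^2(hx).$$
This function is locally Hölder on $H^b\times M$. For $x\in M^{\rm reg}$, its critical points in $h$ are the zeros of the real moment map.

Along a geodesic $e^{it\eta}h$ of $K^b\backslash H^b$, the second derivative of $\mathcal K$ is a fixed positive multiple of the squared norm of the Killing field of $\eta$. By (N1), $\mathcal K(\cdot,x)$ is uniformly convex, with a constant independent of $x$. By continuity this holds for singular $x$ too. So $\mathcal K(\cdot,x)$ has a unique minimum modulo $K^b$, and the minimum stays in a compact set when $x$ does.

Therefore every $H^b$-orbit in the complex zero level of $\mathcal V^{\rm reg}$ meets the real zero level in exactly one $K^b$-orbit. The hyperkähler quotient [HKLR] is thus a hyperkähler metric on $(M,\omega)$, with potential
$$\mathcal K_M(x)=\min_h\mathcal K(h,x).$$

This metric is tame.

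* **(T1).** Paths in $M^{\rm reg}$ lift horizontally to paths of the same length in $\mathcal V^{\rm reg}$. Bounded subsets of $\mathcal V^{\rm reg}$ are relatively compact in $\mathcal V$.
* **(T2).** A function $f\in\mathbb C[M]$ extends from the complex zero level to a regular function on $\mathcal V$. Its gradient on the quotient is bounded by the gradient of the extension at the minimizing points. These points stay in a compact set when $x$ does.
* **(T3).** Locally, $\mathcal K_M$ is the minimum of a Hölder function over a fixed compact set.

Lemma 5.1 gives part 1 of Theorem A.

The diagonal $SU(2)$-action preserves the hyperkähler zero level and descends to $M^{\rm reg}$. By (N2) and (3), its circle acts by the grading of $M$. By (N3), each of the $b$ factors $\mathcal P_{1/b}$ contributes $dq/b$ to $\iota_N\omega$, while $Y_b$ contributes zero. This proves part 2. Note also that the centre of $K$ acts on $M$ by triholomorphic isometries commuting with $SU(2)$.

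### 6.3. Central tori acting trivially

In general, let $\Lambda_0\subset\Lambda$ be the sublattice killed by all roots and weights. Let $G_0\subset G$ be the corresponding central torus. Let $\mathfrak a_0\subset\mathfrak t^*$ be the span of the linear functions $\kappa(\lambda,\cdot)$ for $\lambda\in\Lambda_0$. The $v_\lambda$ with $\lambda\in\Lambda_0$ are units of $\mathbb C[M]$.

Define $M'\subset M$ by setting these units equal to 1 and the functions in $\mathfrak a_0$ equal to 0. The Hamiltonian flow of $\log v_\lambda$ translates the coefficients $f_\mu(\varphi)$ along $\lambda$, and is complete because its generator is locally nilpotent. The flows of $\mathfrak a_0$ are given by the centre of $H$.

These flows commute, and they give a symplectic covering
$$T^*\mathfrak a_0\times M'\to M.$$
The deck group is a lattice. It acts by translations on $\mathfrak a_0$, and through the compact centre on $M'$.

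The variety $M'$ inherits the properties in Proposition 3.1 for $(G/G_0,E)$, with $X'\subset X$ cut out by the same equations. So §6.2 applies to $M'$, with the restriction of $\kappa$ to $\Lambda_0^\perp$. Give $T^*\mathfrak a_0$ the flat metric of the abelian Nahm equations with $\ell=1$. The product metric and its $SU(2)$-action descend to $M$, and satisfy parts 1 and 2.

### 6.4. The twistor space

The twistor space is $\mathcal Z=SU(2)\times_{U(1)}M^{\rm reg}$, and $SU(2)$ acts on it holomorphically. The Borel subalgebra spanned by $N$ and the circle generator acts on the fibre over $I_1$ through the $(1,0)$-parts of these fields. By part 2, these are the Hamiltonian field of $q$ and the grading field.

The flow of $q$ is complete. It is the action of $\exp(\pm ts)\in J_s$, which multiplies $v_\lambda$ by $e^{\pm t\kappa(\lambda,\varphi)}$. So the Borel subgroup $B_0\subset SL_2(\mathbb C)$ acts on $M^{\rm reg}$.

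The natural diffeomorphism $\mathcal Z\to SL_2(\mathbb C)\times_{B_0}M^{\rm reg}$ is $SU(2)$-equivariant, and its differential is complex linear at all points of one fibre. It is therefore holomorphic. The two standard trivializations of $SL_2(\mathbb C)\to\mathbb P^1$ differ by $\operatorname{diag}(\zeta,\zeta^{-1})\exp(N/\zeta)$. For a suitable choice of the phase of $\zeta$, this gives (1).

The real structure is $[a,x]\mapsto[aj^{-1},jx]$. The map $\tau f=\overline{j^*f}$ is an antilinear graded Poisson automorphism of the holomorphic functions on $M$. Since $j$ conjugates the complex moment maps, $\tau$ acts on $\mathbb C[\mathfrak c]$ by conjugation with respect to $i\Lambda_{\mathbb R}$. Lift it to $\tilde M$ by $\tau\nu=-\nu$ for integral weights $\nu$.

Then $\tau v_\lambda$ has $A$-weight $-\lambda$, so $\tau v_\lambda=c_\lambda v_{-\lambda}$. Here $c_\lambda$ is meromorphic of degree zero on $\mathfrak t$, and holomorphic on $\mathfrak t_\delta$. Applying $\tau$ to the products and brackets of the $v_\lambda$ gives
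$$c_{\lambda+\mu}=\pm c_\lambda c_\mu,\qquad\partial_\mu\log c_\lambda=\partial_\lambda\log c_\mu.$$

Let $k(\lambda)$ be the order of $c_\lambda$ along a wall $\alpha=0$. The first identity shows that $k$ is linear. It is invariant under the reflection in $\alpha$, so $k(\alpha^\vee)=0$. The second identity gives $\alpha(\mu)k(\lambda)=\alpha(\lambda)k(\mu)$. Taking $\mu=\alpha^\vee$ shows that $k=0$. So $c_\lambda$ is entire of degree zero, hence constant. This completes the proof of Theorem A. ∎

## 7. Masses

Let $G$ be a normal subgroup of a compact connected group $\hat G$, with quotient a torus. Suppose that $E$ extends to $\hat G$, that $\hat M=\mathcal C_3(\hat G;E)$ is defined, and that no central circle of $\hat G$ acts trivially on $E$. The complex torus $A_F$ dual to $\hat G/G$ acts on $\hat M$, with homogeneous moment map $\mu_F$.

For a character $m_1$ of $A_F$ and $m_{\mathbb C}\in(\operatorname{Lie}A_F)^*$, the massive Coulomb branch is [BFN, §3]
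$$M_m=\mu_F^{-1}(m_{\mathbb C})/\!/_{m_1}A_F.$$
Call $m=(m_1,m_{\mathbb C})$ *generic* if it is not annihilated by the Lie algebra of any positive-dimensional stabilizer of a point of $\hat M$. This excludes finitely many subspaces of real codimension at least 3.

**Corollary 7.1.** *For generic $m$, the smooth locus of $M_m$ has a hyperkähler metric, compatible with its symplectic form, whose bounded sets are relatively compact in $M_m$. If $M_m$ is smooth, it is a complete hyperkähler manifold.*

*Proof.* Suppose that $\eta\in\operatorname{Lie}A_F$ fixes a semistable point $x$ of the level set. Then $m_1(\eta)=0$. Also $m_{\mathbb C}(\eta)=0$, because on the symplectic leaf through $x$ the moment map is $\pm\frac12\omega(\xi_0,\eta)$, where $\xi_0$ generates the grading. By genericity, stabilizers of such points are finite, and semistable points are stable.

By the local description in Lemma 2.2, $M_m$ is locally the quotient of a symplectic slice by a finite group. This group acts faithfully and symplectically, hence freely in codimension one. By purity of the branch locus, $M_m^{\rm reg}$ is the image of the smooth points with trivial stabilizer.

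Take the hyperkähler quotient of this locus by the compact form of $A_F$. To identify it with $M_m^{\rm reg}$, we must show that the convex function
$$a\mapsto\mathcal K_{\hat M}(ax)-\log|a^{m_1}|$$
is proper when $x$ is stable, and unbounded below when $x$ is unstable. It suffices to examine rays $a_t=e^{t\eta}$.

If $a_tx$ converges, then $\mathcal K_{\hat M}(a_tx)$ is bounded, and the Hilbert–Mumford criterion gives the required behaviour. If $a_tx$ does not converge, some regular function grows exponentially along it. We claim that the potential then has infinite asymptotic slope.

Suppose instead that $\mathcal K_{\hat M}(a_tx)=O(t)$, and let $h_t$ be the minimizers from §6.2. The point $s(a_tx)$ is constant, and $\phi(\cdot,s)$ is uniformly convex. Hence $h_t$ stays within distance $O(\sqrt t)$ of the identity coset, and $r^2(h_ta_tx)=O(t)$. Every regular function on $Y_b$ lies in a finite-dimensional module and grows polynomially in $r$. So it is $e^{O(\sqrt t)}$ along $a_tx$, a contradiction. This proves the identification.

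Finally, bounded subsets of the quotient lift to bounded subsets of $\hat M$, which are relatively compact. Their images in the affine quotient are then relatively compact, and $M_m$ is proper over the affine quotient. ∎
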